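\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Adaptive Preparation of Levin-Wen States\\ Six Rounds of Measurement at Finite Ancilla Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been conjectured that Fibonacci anyons and non-solvable quantum doubles cannot be prepared by finite-depth local circuits with measurements and feedforward. We show that this is false if the number of ancillas per site is bounded on average. For every unitary fusion category, the Levin-Wen ground state on the infinite plane is prepared exactly and deterministically by a nearest-neighbour circuit of bounded depth, with six rounds of measurement and a finite density of ancilla qubits. If the number of ancillas per site is bounded uniformly, we lower the best known depth on an $L\times L$ square from $O(\log L)$ to
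$$O(\log L/\log\log L).$$
Logarithmic depth is therefore not optimal for any Levin-Wen model.
\end{abstract}

\section{Introduction}

A local unitary circuit of bounded depth cannot create topological order from a product state \cite{BHV,HaahInv}. The obstruction is a light cone, and it is insensitive to the dimensions of the sites. Measurements change this, because their outcomes can be processed globally and used to choose later gates. One round of measurement, or \emph{shot}, produces the toric code \cite{RBH}. Finitely many shots produce the quantum double of any solvable group \cite{TTVV,BKKK,TVV}, and more generally the solvable anyon theories with a gapped boundary \cite{RTW}.

Tantivasadakarn, Vishwanath and Verresen \cite{TVV} proposed to order topological phases by the number of shots they require. They conjectured that non-solvable quantum doubles and Fibonacci anyons cannot be reached with finitely many shots. For a general Levin-Wen model \cite{LW} on an $L\times L$ square, the best protocol known to us is that of Lu, Lessa, Kim and Hsieh \cite{LLKH}. It runs the renormalisation circuit of \cite{KRV} by teleportation and has depth $O(\log L)$.

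Any such question needs a restriction on ancillas, since otherwise the whole state can be made at one site and teleported into place. One may bound the number $m_v$ of ancilla qubits at a site $v$ uniformly. One may also ask that each $m_v$ be finite, as in the stable equivalence of \cite{HaahSub}, and that the total number of ancillas be extensive. We settle the problem under the second restriction. Write $\omega_\caC$ for the Levin-Wen ground state on $\Z^2$ based on a unitary fusion category $\caC$.

\begin{theorem}\label{thm:main}
For every $\caC$ and every integer $p\ge1$, there is an adaptive nearest-neighbour circuit with $3p+3$ shots which prepares $\omega_\caC$ exactly, for all measurement outcomes, and satisfies
$$\sup_{L\ge1}\ \frac1{L^2}\sum_{v\in[-L,L]^2}m_v^{\,p}<\infty .$$
Its depth is at most an absolute constant times $p$.
\end{theorem}

At finite ancilla density, then, six shots suffice for all Levin-Wen states, solvable or not. The circuit does apply large gates at rare sites. Under the uniform restriction we do not decide whether constant depth is possible, but we improve on the logarithmic bound.

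\begin{theorem}\label{thm:bounded}
For every $\caC$ and $L=2^K$, the Levin-Wen state on the $L\times L$ square is prepared exactly, for all measurement outcomes, by an adaptive nearest-neighbour circuit with $O(1)$ ancillas at every site and depth $O(\log L/\log\log L)$.
\end{theorem}

Both theorems are proved in Section \ref{sec:proofs}. We also show there that, with uniformly bounded ancillas, ruling out depth $O(\log\log L)$ for a single finite gauge group would separate $\mathsf{TC}^0$ from $\mathsf{NC}^1$.

Bols and Kj\ae r \cite{BK1,BK2} identify the superselection category of $\omega_\caC$ with the Drinfeld center $Z(\caC)$. They use the isomorphism between local ground spaces and skein modules to turn morphisms into unitary gates. A product of such gates is determined by its effect on skeins, so the gates along a long path can be regrouped. We use the same isomorphism, and arrange the gates that glue two ground states along a loop into a tree of bounded height.

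Merging layers of the renormalisation circuit would not give Theorem \ref{thm:main}. A layer that refines spacing $S$ to spacing $s$ by teleporting from one site per block uses about $S/s^2$ ancillas per site, so bounded density leaves of order $\log\log L$ layers. We instead cut the plane along disjoint nested loops of all sizes, and glue along all of them simultaneously. Such nested families are familiar from descriptive combinatorics \cite{CJMST}, and trees of teleported gates have been used on spin chains in \cite{MSWC,LDWV}. The recent preprint \cite{Magic} collapses the depth hierarchy of circuits with fan-out and also treats quantum double states, using circuits whose geometry differs from that of the model. Our circuits respect the geometry, and we do not use that work.

Section \ref{sec:model} fixes the states and the circuit model, and Section \ref{sec:skein} provides the gates. The nested loops are constructed in Section \ref{sec:loops}. Section \ref{sec:bounded} contains the tools for uniformly bounded ancillas. Appendix \ref{app} proves an exact constant-depth synthesis of arbitrary unitaries, which is needed only for Theorem \ref{thm:bounded}.

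\section{Levin-Wen states and adaptive circuits}\label{sec:model}

We fix $\caC$, with quantum dimensions $d_a$ and $\caD^2=\sum_a d_a^2$. Constants in $O(\cdot)$ may depend on $\caC$ unless they are called absolute.

\subsection{Levin-Wen states}

By a \emph{graph} we mean a finite connected graph embedded in the sphere, with loops and multiple edges allowed. A vertex $v$ of valence $n$ carries the space
$$\caH_v=\bigoplus_{a_1,\dots,a_n\in\operatorname{Irr}\caC}\caC(1\to a_1\otimes\cdots\otimes a_n)$$
with the trace inner product. We store it in a \emph{register} of $O(n)$ qubits.

A \emph{labelling} $x$ of a graph $\Gamma$ assigns a simple object $x_e$ to each edge and a compatible orthonormal basis vector to each vertex. It determines a product vector $\ket x$ and, by the graphical calculus, a number $\ev(x)$. If $\Gamma$ has $F$ faces, its Levin-Wen state is
\begin{equation}\label{eq:state}
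\Psi_\Gamma=\caD^{1-F}\sum_x\Big(\prod_e d_{x_e}^{1/2}\Big)\,\overline{\ev(x)}\,\ket x .
\end{equation}

A square $Q\subset\Z^2$ is a graph. Giving the missing edges the trivial label, we regard $\Psi_Q$ as a state of the four-valent spins in $Q$. It satisfies every plaquette constraint of the Levin-Wen Hamiltonian inside $Q$. There is exactly one state on $\Z^2$ that satisfies all plaquette constraints \cite{JNPW}, \cite[Prop.~2.1]{BK1}, and this state is $\omega_\caC$.

\subsection{Adaptive circuits}

\begin{definition}
Let each site $v$ carry its spin and $m_v<\infty$ ancilla qubits, initially in a product state. An \emph{adaptive circuit} of depth $T$ has $T$ layers. A layer applies unitaries to disjoint sites or pairs of neighbouring sites, and may then measure ancillas in the computational basis. A layer with measurements is a \emph{shot}. Each unitary may depend on finitely many earlier outcomes, obtained anywhere. The circuit \emph{prepares} a state if the spins end in that state whatever the outcomes are.
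\end{definition}

This makes sense on $\Z^2$, because each local observable depends on only finitely many gates and outcomes.

\begin{lemma}[Teleportation]\label{lem:tele}
Suppose that some qubits are each given a finite lattice path starting at their site, and that these paths visit each site $v$ a total of $n_v<\infty$ times. Then all the qubits can be moved to the ends of their paths with one shot, in absolutely bounded depth, using $O(n_v)$ ancillas at $v$.
\end{lemma}

\begin{proof}
In four layers, create a Bell pair on every edge of every path. Make a Bell measurement at every site of each path except the last. The qubit arrives with a Pauli error given by two parities of the outcomes on its path, and we correct this error. The measured ancillas can be reset and reused.
\end{proof}

\section{Gates from skein theory}\label{sec:skein}

Consider a disk whose boundary avoids the vertices of $\Gamma$ and meets its edges transversally. Suppose that the part $\Delta$ of $\Gamma$ inside the disk is connected and contains a vertex. We call the edge ends crossing the boundary the \emph{legs} of $\Delta$. To \emph{contract} $\Delta$ is to replace it by a single vertex with the same legs, giving a graph $\Gamma/\Delta$.

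The next lemma is the form of the skein isomorphism \cite[Prop.~4.4]{BK1} that we need; see also \cite{KRV}.

\begin{lemma}[Replacement]\label{lem:replace}
Let $\Gamma'$ arise from $\Gamma$ by replacing $\Delta$ with another such part $\Delta'$ having the same legs. Then a unitary on the registers of $\Delta$ and some blank qubits maps $\Psi_\Gamma$ to $\Psi_{\Gamma'}$, leaving the surplus qubits blank. It depends only on $\Delta$ and $\Delta'$. The number of qubits involved is at most proportional to the sum of the valences in $\Delta$ and $\Delta'$.
\end{lemma}

\begin{proof}
A labelling $x$ of $\Delta$ evaluates to a vector $\ev_\Delta(x)$ in the space of the contracted vertex. If $\Delta$ has $F_\Delta$ interior faces, then
\begin{equation}\label{eq:resolution}
\sum_x\Big(\prod_{e\text{ interior}}d_{x_e}\Big)\ket{\ev_\Delta(x)}\bra{\ev_\Delta(x)}=\caD^{2F_\Delta}\,\mathrm{id}.
\end{equation}
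To see this, first contract a spanning tree. This leaves the left side unchanged, because the composites of basis vectors along an edge labelled $a$, multiplied by $d_a^{1/2}$, form an orthonormal basis. Then remove the remaining loops, innermost first. The partial trace $\mathrm{tr}_a$ satisfies $\mathrm{tr}_a\mathrm{tr}_a^*=d_a$, so each loop contributes $\sum_ad_a^2=\caD^2$.

By \eqref{eq:resolution}, the map
$$V_\Delta\phi=\caD^{-F_\Delta}\sum_x\Big(\prod_{e\text{ interior}}d_{x_e}^{1/2}\Big)\langle\ev_\Delta(x),\phi\rangle\,\ket x$$
is an isometry. Evaluation can be carried out inside the disk first, and $\Gamma$ has $F_\Delta$ more faces than $\Gamma/\Delta$. Hence \eqref{eq:state} gives $V_\Delta\Psi_{\Gamma/\Delta}=\Psi_\Gamma$. Since $\Gamma/\Delta=\Gamma'/\Delta'$, the partial isometry $V_{\Delta'}V_\Delta^*$ maps $\Psi_\Gamma$ to $\Psi_{\Gamma'}$. Pad both sides with blank qubits and extend it to a unitary.
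\end{proof}

Contracting the whole graph shows that $\Psi_\Gamma$ is a unit vector. Replacements in disjoint disks can be made simultaneously.

\begin{lemma}\label{lem:bridge}
If deleting an edge separates $\Gamma$ into $\Gamma_1$ and $\Gamma_2$, then this edge has the trivial label in $\Psi_\Gamma$, and $\Psi_\Gamma=\Psi_{\Gamma_1}\otimes\Psi_{\Gamma_2}$.
\end{lemma}

\begin{proof}
If the edge has label $a$, then one side evaluates to a vector in $\caC(1\to a)$, which vanishes unless $a=1$. For $a=1$ the evaluation factorises. So does the prefactor in \eqref{eq:state}, since $F=F_1+F_2-1$.
\end{proof}

\section{Gluing along nested loops}\label{sec:loops}

Fix an integer $t\ge2$. In this section each register is assigned to a lattice site, and a gate may act on registers at distant sites. We say that a sequence of layers of gates has \emph{width $b$ on} a set $S\subset\Z^2$ if the following hold:
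\begin{itemize}
\item every gate acts on $O(b)$ qubits;
\item every gate comes with a connected subset of $S$ containing the sites of its input and output registers;
\item within a layer, these subsets are disjoint.
\end{itemize}

\subsection{The Gluing Lemma}

Let $\Gamma$ be a finite connected subgraph of $\Z^2$, and let $c$ be a cycle in $\Gamma$. Let $\Gamma_\inn$ consist of $c$ and everything inside it, and let $\Gamma_\out$ consist of $c$ and everything outside it. Each of these graphs has its own copy of the registers on $c$.

\begin{lemma}[Gluing]\label{lem:glue}
Suppose that $c$ has length at most $b^t$, where $b$ is an integer. Then $2t-1$ layers of gates, of width $b$ on $c$, map $\Psi_{\Gamma_\inn}\otimes\Psi_{\Gamma_\out}$ to the product of $\Psi_\Gamma$ with a fixed state of leftover qubits. They act only on the two copies of $c$ and on blank qubits. They depend only on $c$ and the edges incident to it.
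\end{lemma}

\begin{proof}
We first define a circuit $W_\Gamma$. Divide the cycle into paths of $b$ consecutive vertices, the last path possibly shorter. Each path has two legs along the cycle, some legs pointing inwards, and some legs pointing outwards. Using Lemma \ref{lem:replace}, replace it by three vertices joined by two edges,
$$u_\inn\ \text{---}\ w\ \text{---}\ u_\out .$$
Here $u_\inn$ takes the inward legs, $u_\out$ takes the outward legs, and $w$ takes the two legs along the cycle. This gate acts on $O(b)$ qubits. Assign the three new registers to the site of the first vertex of the path.

The vertices $w$ are four-valent and form a shorter cycle, on which we repeat the step. The gates of the $j$-th layer belong to disjoint arcs of $c$ of length at most $b^j$. After $t$ layers the cycle is a single vertex $w$ with a loop. These $t$ layers form $W_\Gamma$.

At this point the vertices $u_\inn$ form a tree that collects all inward legs of $c$. Let $T_\inn$ be this tree together with the part of $\Gamma$ inside $c$, and define $T_\out$ likewise. Each of them is attached to the rest of the graph by a single edge ending at $w$. Lemma \ref{lem:bridge} gives
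$$W_\Gamma\Psi_\Gamma=\Psi_{T_\inn}\otimes\Psi_\circ\otimes\Psi_{T_\out},$$
where $\Psi_\circ$ is the state of one vertex with a loop.

Now make the same construction for $\Gamma_\inn$ and $\Gamma_\out$, with the same arcs. In $\Gamma_\inn$ nothing is attached to the outer tree, so all labels on that tree are trivial. The same holds for the inner tree of $\Gamma_\out$. Omitting these fixed registers,
$$W_{\Gamma_\inn}\Psi_{\Gamma_\inn}=\Psi_{T_\inn}\otimes\Psi_\circ,\qquad
W_{\Gamma_\out}\Psi_{\Gamma_\out}=\Psi_\circ\otimes\Psi_{T_\out}.$$
We therefore apply $W_{\Gamma_\inn}\otimes W_{\Gamma_\out}$, set one copy of $\Psi_\circ$ aside, and apply $W_\Gamma^{-1}$. In each of the first $t$ layers we merge the two gates belonging to each arc. The two middle layers each have a single gate, and we merge those as well. This leaves $2t-1$ layers.
\end{proof}

\subsection{Nested squares and their frames}

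A \emph{square of level $0$} is a single site. A \emph{square $Q$ of level $k\ge1$} consists of a $2\times2$ array of disjoint adjacent squares of level $k-1$, called its \emph{children}, and the cycle $\partial Q$ of sites that surrounds them. The side lengths obey $a_k=2a_{k-1}+2$, so
$$a_k=3\cdot2^k-2 .$$
For level $0$ we put $\partial Q=Q$. The sets $\partial Q'$, where $Q'$ runs over $Q$ and its descendants, partition the sites of $Q$.

For $k\ge1$, the \emph{frame} $P_Q$ is the subgraph of $\Z^2$ induced on $\partial Q$ and the boundaries of the four children. Put $b_k=\lceil(4a_k)^{1/t}\rceil$.

\begin{lemma}\label{lem:frame}
If $Q$ has level $k\ge1$, then $\Psi_{P_Q}$ is produced from blank qubits by $t+1$ layers of gates of width $b_k$ on $P_Q$.
\end{lemma}

\begin{proof}
Apart from a bounded number of vertices near nine junctions, $P_Q$ consists of twelve straight ladders, possibly empty. Eight join a child to $\partial Q$, and four join two children. Each ladder has at most $a_k$ rungs and meets the rest of $P_Q$ only at its two ends.

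In the first layer, contract each run of at most $b_k$ consecutive rungs to one vertex, which is four-valent. In each later layer, contract runs of at most $b_k$ consecutive vertices. Assign each new register to a site of its run. After $t$ layers every ladder is one vertex, and the whole graph has bounded size. One more gate contracts it to a vertex without legs, whose space is one-dimensional. Run these gates backwards.
\end{proof}

\begin{proposition}\label{prop:parallel}
Let $Q$ have level at least $1$, and let $Q'$ run over $Q$ and its descendants of level at least $1$. Start from $\bigotimes_{Q'}\Psi_{P_{Q'}}$ and apply the circuits of Lemma \ref{lem:glue} along all cycles $\partial Q'$ with $Q'\ne Q$ simultaneously. The result is $\Psi_Q$.
\end{proposition}

\begin{proof}
The cycle $\partial Q'$ has one copy in the frame of $Q'$ and one in the frame of its parent. Different cycles are disjoint, so their circuits act on disjoint qubits and may be applied in any order.

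We use induction on the level. At level $1$ we have $P_Q=Q$. At higher levels, the cycles strictly inside the children $Q_1,\dots,Q_4$ produce $\Psi_{Q_1},\dots,\Psi_{Q_4}$. For $i=1,\dots,4$, apply Lemma \ref{lem:glue} to $\Gamma=P_Q\cup Q_1\cup\dots\cup Q_i$ and $c=\partial Q_i$. Here $\Gamma_\inn=Q_i$, and $\Gamma_\out$ is the graph of the previous step, which is $P_Q$ for $i=1$. The last graph is $Q$.
\end{proof}

\section{Uniformly bounded ancillas}\label{sec:bounded}

For Theorem \ref{thm:bounded} we return to renormalisation. On a coarse grid most lattice sites are idle, and we use them to carry out many renormalisation steps at once.

\subsection{Refinement of grids}

Let $L$ and $s\le L$ be powers of two. Let $\Gamma_s$ be the square grid with one vertex for each $s\times s$ block of the $L\times L$ square. Its registers sit at the lower left corners of the blocks. Thus $\Gamma_L$ is a single vertex and $\Gamma_1$ is the whole square.

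\begin{lemma}\label{lem:refine}
Let $r\le L/s$ be a power of two. Five layers of gates map $\Psi_{\Gamma_{rs}}$ to $\Psi_{\Gamma_s}$. Each gate acts on $O(r^2)$ qubits within one block of side $rs$ or two adjacent ones, and each such block is used at most once per layer.
\end{lemma}

\begin{proof}
We describe the inverse. Contract the part of $\Gamma_s$ in each block of side $rs$. Neighbouring vertices are now joined by $r$ parallel edges. For each neighbouring pair, use Lemma \ref{lem:replace} to replace these edges by a single edge. The pairs can be treated in four layers.
\end{proof}

\subsection{Layout of small circuits}

\begin{lemma}\label{lem:layout}
Divide the square into $B\times B$ cells. Consider an adaptive circuit of two-qubit gates and depth $T$, with $O(B)$ qubits assigned to each cell. Suppose that each gate acts within one cell or two adjacent cells. Then the circuit can be run on the lattice in depth $O(T)$, with $O(1)$ ancillas per site.
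\end{lemma}

\begin{proof}
Store the qubits of each cell on its diagonal, $O(1)$ per site. To apply a gate, teleport one qubit along its row and then along the column of the other qubit, apply the gate there, and teleport it back. Each row and each column of a cell contains one diagonal site. Hence every site lies on $O(1)$ paths in each layer, and Lemma \ref{lem:tele} applies.
\end{proof}

A \emph{fan-out gate} adds one control bit to any number of target bits. It has an exact adaptive circuit of two-qubit gates, of constant depth and linear size \cite{BKP}. Lemma \ref{lem:layout} therefore also allows fan-out gates within a cell.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:bounded}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $t=p+1$. Choose squares $\{0\}=Q^{(0)}\subset Q^{(1)}\subset\cdots$ such that $Q^{(k)}$ is alternately the lower left and the upper right child of $Q^{(k+1)}$. Then $Q^{(k)}$ has distance at least $a_k$ from $\partial Q^{(k+2)}$. In particular these squares exhaust $\Z^2$. Together with their descendants they form a nested family whose boundaries partition $\Z^2$. The \emph{level} of a site is the level of the square on whose boundary it lies.

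First prepare the states of all frames in parallel by Lemma \ref{lem:frame}. Then apply Lemma \ref{lem:glue} along all cycles in parallel, with $b=b_k$ at level $k$. This takes $(t+1)+(2t-1)=3t$ layers of gates.

We execute each gate at one site of its connected set. After each layer we use Lemma \ref{lem:tele} once. It sends the outputs to their assigned sites, and the inputs of the next layer onwards to the sites where they are needed. All paths run inside the connected sets of the gates concerned. At the end an on-site unitary transfers each register to the spin. This is an adaptive circuit with $3t$ shots, and its depth is at most an absolute constant times $t$.

The spins in the interior of $Q^{(K)}$ are affected only by the frames in $Q^{(K)}$ and the cycles strictly inside it. By Proposition \ref{prop:parallel}, their final state is the restriction of $\Psi_{Q^{(K)}}$, for all outcomes. Since $K$ is arbitrary, every plaquette constraint holds, and the state is $\omega_\caC$.

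It remains to count ancillas. A site $v$ of level $k$ lies on at most one cycle, of level $k$, and in at most two frames, of levels $k$ and $k+1$. In each layer it therefore meets at most two of the connected sets. So it hosts $O(b_{k+1})$ new qubits and lies on $O(b_{k+1})$ paths. Using fresh ancillas in every layer, we get
$$m_v=O(t\,2^{k/t}).$$
The square $Q^{(K)}$ contains at most $4^{K-k}\cdot4a_k\le12\cdot4^K2^{-k}$ sites of level $k$. Hence
$$\sum_{v\in Q^{(K)}}m_v^{\,p}\le C\,4^K\sum_{k\ge0}2^{-k+kp/(p+1)}\le C'\,4^K,$$
where $C$ and $C'$ depend only on $\caC$ and $p$. Every box $[-L,L]^2$ lies in some $Q^{(K)}$ with $2^K=O(L)$, and the theorem follows.
\end{proof}

\begin{remark}
On a finite square of side $L=a_K$, the same circuit prepares $\Psi_Q$ with $O(L^2)$ qubits in total for fixed $p$. Its largest site has $O(L^{1/(p+1)})$ qubits. The only feedforward is by Pauli operators chosen according to parities of outcomes.
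\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
We may assume that $K$ is large. Put $B=2^{\lceil K/\log_2K\rceil}$. Let $r$ be the largest power of two with $r^2\le\varepsilon\log_2B$, where $\varepsilon>0$ is a small constant depending on $\caC$. We pass from $\Gamma_L$ to $\Gamma_1$ by Lemma \ref{lem:refine}.

From $\Gamma_L$ to $\Gamma_B$ we refine by the factor $r$ at each step, except for one smaller factor if needed. Use cells of side $B$. The $O(r^2)$ qubits of a gate are brought to one cell, and later sent out again, by teleportation along paths of cells. Each cell lies on $O(r^2)$ such paths. Inside the cell we implement the gate by Proposition \ref{prop:synthesis}, in constant depth. This needs $2^{O(r^2)}$ qubits, which is at most $B$ if $\varepsilon$ is small enough. By Lemma \ref{lem:layout}, each step has depth $O(1)$ and uses $O(1)$ ancillas per site. There are $O(K/\log r)=O(K/\log K)$ such steps.

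From $\Gamma_B$ to $\Gamma_1$ we refine by factors of two, as in \cite{LLKH}. Each gate now has $O(1)$ qubits, and we route them inside its blocks. By Lemma \ref{lem:tele}, each step again has depth $O(1)$ and uses $O(1)$ ancillas per site. There are $\log_2B=O(K/\log K)$ such steps. Ancillas are reset and reused between steps.
\end{proof}

The same argument shows that a matching lower bound would require a separation of complexity classes.

\begin{proposition}
If $\mathsf{NC}^1\subseteq\mathsf{TC}^0$ for non-uniform circuits, then Theorem \ref{thm:bounded} holds with depth $O(\log\log L)$ for $\caC=\mathsf{Vec}_G$ and every finite group $G$.
\end{proposition}

\begin{proof}
A labelling of $\Delta$ is now an assignment of group elements to the regions of the disk, with one boundary region set to $1$. The edge labels are the ratios of adjacent regions. To implement $V_\Delta$, compute the boundary regions from the legs, and put the interior regions in uniform superposition. Then compute the vertex registers, and use them to erase the regions and the input. Each region is a product of edge labels along a dual path, and such products are in $\mathsf{NC}^1$.

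By the hypothesis and fact (a) of Appendix \ref{app}, the gates of Lemma \ref{lem:refine} thus have exact constant-depth fan-out circuits on $r^{O(1)}$ qubits. Using cells of side $s$, we can pass from $\Gamma_{rs}$ to $\Gamma_s$ in constant depth whenever $r\le\max(2,s^{\varepsilon})$, for a fixed $\varepsilon>0$. So $O(\log\log L)$ steps suffice.
\end{proof}

\appendix
\section{Exact constant-depth circuits for arbitrary unitaries}\label{app}

The approximate form of the following statement, and the idea of encoding a state in one excitation of many oscillators, are due to Nehoran and Yuen \cite{NY}. We need an exact version, and give a proof that does not rely on that work.

\begin{proposition}\label{prop:synthesis}
There is an absolute constant $C$ such that every unitary $U$ on $n$ qubits is implemented exactly by a circuit of two-qubit gates and fan-out gates, of depth at most $C$, on at most $2^{Cn}$ qubits. All ancillas start and end in $\ket0$.
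\end{proposition}

\subsection{Shallow operations}

Put $N=2^n$. Call an operation \emph{shallow} if it has such a circuit of absolutely bounded depth on $N^{O(1)}$ qubits. Bounded products, inverses and controlled versions of shallow operations are shallow. So are $N^{O(1)}$ shallow operations run in parallel. We use two further facts.

\begin{enumerate}
\item[(a)] If $f$ has a threshold circuit of constant depth and size $N^{O(1)}$, then $\ket{x,y}\mapsto\ket{x,y\oplus f(x)}$ is shallow, with no error \cite{HS,TT}. This covers OR, arbitrary functions of $O(n)$ bits, and sums of $N^{O(1)}$ integers. In particular, conversion between binary and one-hot encodings is shallow.

\item[(b)] Any state of $O(n)$ qubits has a shallow preparation \cite{Ros}. Indeed, write its amplitudes as $e^{i\theta_x}\prod_j\alpha(x_j|x_{<j})$, where the $\alpha^2$ are conditional probabilities. For each prefix $y$ prepare a qubit $\sum_b\alpha(b|y)\ket b$. Following these qubits from the empty prefix determines a string $x$, which we compute by (a). Given $x$, each of these qubits is in a known pure state and can be reset. Finally apply the phase $e^{i\theta_x}$ in the one-hot encoding.
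\end{enumerate}

\subsection{An approximate implementation}

\begin{lemma}\label{lem:approx}
There is a shallow unitary $W$ whose block $A=\bra{0\cdots0}W\ket{0\cdots0}$, taken over all ancillas, satisfies $\|A-U\|\le1/N$.
\end{lemma}

\begin{proof}
The real orthogonal matrix
$$S=\begin{pmatrix}\operatorname{Re}U&-\operatorname{Im}U\\ \operatorname{Im}U&\operatorname{Re}U\end{pmatrix}$$
maps $(\psi,-i\psi)$ to $(U\psi,-iU\psi)$. Put $d=4N$ and define the orthogonal map $R(x,y)=(-S^{\mathsf T}y,Sx)$ of $\mathbb R^d$. Since $R(x,0)=(0,Sx)$, it suffices to implement $R$ on $\mathbb C^d$.

The map $R$ is the composite of the three shears
$$y\mapsto y+Sx,\qquad x\mapsto x-S^{\mathsf T}y,\qquad y\mapsto y+Sx .$$
In these shears, round every product of a matrix entry and a coordinate to an integer. This gives a bijection $\tilde R$ of $\Z^d$ with $|\tilde Rz-Rz|\le\eta:=7d^{3/2}$ for all $z$.

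Let $\sigma\ge\eta^2$ be a power of $N$, to be fixed below. Put
$$h_0(u)=(\pi\sigma^2)^{-1/4}e^{-u^2/2\sigma^2},\qquad h_1(u)=\sqrt2\,(u/\sigma)\,h_0(u).$$
Let $\ket{h_0}$ and $\ket{h_1}$ be their normalised restrictions to the integers with $|u|\le\sigma^2$. We store integers modulo $2^w$, where $w=O(n)$ is large enough that the rounded shears never overflow on such inputs. By (a), $\tilde R$ is then shallow.

The isometry $\ket j\mapsto\ket{h_j}$ is also shallow. Prepare $\ket{h_j}$ controlled on $j$, using (b). This state has eigenvalue $(-1)^j$ under $u\mapsto-u$, so a controlled reflection between two Hadamard gates resets $j$.

Encode a unit vector $\psi\in\mathbb C^d$ in one-hot form and apply this isometry to all $d$ qubits. Up to an $\ell^2$-error of $d^{O(1)}/\sigma$ from normalisation and truncation, the result is the function
$$f_\psi(z)=\frac{\sqrt2}{\sigma}\Big(\sum_i\psi_iz_i\Big)g(z),\qquad g(z)=\prod_ih_0(z_i),$$
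on $\Z^d$. As functions on $\mathbb R^d$, these satisfy $f_{R\psi}(Rz)=f_\psi(z)$. Hence $f_{R\psi}(\tilde Rz)=f_\psi(z+\delta)$ with $|\delta|\le\eta$.

For $|z|\le\sigma^{5/4}$ we have $g(z+\delta)/g(z)=1+O(\eta\sigma^{-3/4})$, and therefore
$$|f_{R\psi}(\tilde Rz)-f_\psi(z)|=O(\eta\,\sigma^{-1/2})\,g(z).$$
By Markov's inequality, $|f_\psi|^2$ has mass $O(d\sigma^{-1/2})$ outside this ball. Both $f_\psi$ and $f_{R\psi}\circ\tilde R$ have norm within $d^{O(1)}/\sigma$ of $1$. It follows that $\tilde R$ maps the encoding of $\psi$ to that of $R\psi$ up to an error $d^{O(1)}\sigma^{-1/4}$, uniformly in $\psi$. Let $W$ encode, apply $\tilde R$ and decode, with $\sigma$ a sufficiently large fixed power of $N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:synthesis}}

\begin{proof}
Expand $U-A=\sum_Pe_PP$ in the $N^2$ Pauli operators. By Cauchy-Schwarz and Lemma \ref{lem:approx},
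$$\sum_P|e_P|\le N\Big(\sum_P|e_P|^2\Big)^{1/2}\le N\|U-A\|\le1 .$$
Adding equal multiples of $1$ and $-1$, we can write $U=A+\sum_j\lambda_jP_j$. Here $\lambda_j\ge0$, $\sum_j\lambda_j=1$, and each $P_j$ is a Pauli operator times a phase.

By (b), prepare a control register with amplitude $2^{-1/2}$ on one special value and amplitude $(\lambda_j/2)^{1/2}$ on each $j$. Apply $W$ on the special value and $P_j$ on the value $j$, and then undo the preparation. This is a shallow unitary $W'$ whose block is exactly $U/2$.

Let $\Pi$ project onto the zero state of all ancillas, and put $J=1-2\Pi$, which is shallow by (a). Using $\Pi W'\Pi=\tfrac12U\Pi$ and the unitarity of $U$, one finds
$$-W'J\,W'^*J\,W'\,\Pi=U\,\Pi .$$
This is one round of oblivious amplitude amplification \cite{BCCKS}, and it gives the required circuit.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BHV} S. Bravyi, M. B. Hastings, F. Verstraete, Lieb-Robinson bounds and the generation of correlations and topological quantum order, Phys. Rev. Lett. 97, 050401 (2006).
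\bibitem{HaahInv} J. Haah, An invariant of topologically ordered states under local unitary transformations, Commun. Math. Phys. 342 (2016).
\bibitem{RBH} R. Raussendorf, S. Bravyi, J. Harrington, Long-range quantum entanglement in noisy cluster states, Phys. Rev. A 71, 062313 (2005).
\bibitem{TTVV} N. Tantivasadakarn, R. Thorngren, A. Vishwanath, R. Verresen, Long-range entanglement from measuring symmetry-protected topological phases, Phys. Rev. X 14, 021040 (2024).
\bibitem{BKKK} S. Bravyi, I. Kim, A. Kliesch, R. Koenig, Adaptive constant-depth circuits for manipulating non-abelian anyons, arXiv:2205.01933.
\bibitem{TVV} N. Tantivasadakarn, A. Vishwanath, R. Verresen, Hierarchy of topological order from finite-depth unitaries, measurement, and feedforward, PRX Quantum 4, 020339 (2023).
\bibitem{RTW} Y. Ren, N. Tantivasadakarn, D. J. Williamson, Efficient preparation of solvable anyons with adaptive quantum circuits, Phys. Rev. X 15 (2025).
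\bibitem{LW} M. Levin, X.-G. Wen, String-net condensation: a physical mechanism for topological phases, Phys. Rev. B 71, 045110 (2005).
\bibitem{LLKH} T.-C. Lu, L. A. Lessa, I. H. Kim, T. H. Hsieh, Measurement as a shortcut to long-range entangled quantum matter, PRX Quantum 3, 040337 (2022).
\bibitem{KRV} R. K\"onig, B. W. Reichardt, G. Vidal, Exact entanglement renormalization for string-net models, Phys. Rev. B 79, 195123 (2009).
\bibitem{HaahSub} J. Haah, Invertible subalgebras, Commun. Math. Phys. 403 (2023), arXiv:2211.02086.
\bibitem{BK1} A. Bols, B. Kj\ae r, Sector theory of Levin-Wen models I, preprint (2025).
\bibitem{BK2} A. Bols, B. Kj\ae r, Sector theory of Levin-Wen models II: Fusion and braiding, arXiv:2603.01936.
\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, Borel asymptotic dimension and hyperfinite equivalence relations, Duke Math. J. 172 (2023).
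\bibitem{MSWC} D. Malz, G. Styliaris, Z.-Y. Wei, J. I. Cirac, Preparation of matrix product states with log-depth quantum circuits, Phys. Rev. Lett. 132, 040404 (2024).
\bibitem{LDWV} L. Lootens, C. Delcamp, D. Williamson, F. Verstraete, Low-depth unitary quantum circuits for dualities in one-dimensional quantum lattice models, Phys. Rev. Lett. 134 (2025).
\bibitem{Magic} The magic hierarchy collapses, preprint, arXiv:2612.47533.
\bibitem{JNPW} C. Jones, P. Naaijkens, D. Penneys, D. Wallick, Local topological order and boundary algebras, arXiv:2307.12552.
\bibitem{BKP} D. Browne, E. Kashefi, S. Perdrix, Computational depth complexity of measurement-based quantum computation, TQC 2010.
\bibitem{NY} B. Nehoran, H. Yuen, All unitaries have constant depth quantum circuits, preprint (2026). Cited from memory.
\bibitem{HS} P. H\o yer, R. \v Spalek, Quantum fan-out is powerful, Theory of Computing 1 (2005).
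\bibitem{TT} Y. Takahashi, S. Tani, Collapse of the hierarchy of constant-depth exact quantum circuits, Comput. Complexity 25 (2016).
\bibitem{Ros} G. Rosenthal, Query and depth upper bounds for quantum unitaries via Grover search, arXiv:2111.07992.
\bibitem{BCCKS} D. W. Berry, A. M. Childs, R. Cleve, R. Kothari, R. D. Somma, Exponential improvement in precision for simulating sparse Hamiltonians, STOC 2014.
\end{thebibliography}

\end{document}
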